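\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A polynomial bound for tame limit cycles]
{A polynomial bound in the restricted Hilbert 16th problem for quadratic
vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focus of a normalized quadratic vector field is surrounded
by at most $\de^{-10^{14}}$ limit cycles that are $\de$--distant from infinity
and from the other real singular points. The earlier explicit bounds, due to
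Ilyashenko--Llibre and to Fishkin, are doubly exponential in $1/\de$. The new
bound is polynomial, and it needs no assumption on the distance from the field
to the centers or to the fields with a line of singular points.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

The second part of Hilbert's 16th problem concerns the number and position of
the limit cycles of planar polynomial vector fields. Bam\'on \cite{Bm} proved
that each quadratic field has finitely many. A recent manuscript of OpenAI
\cite{OA} gives a proof that their number is bounded in terms of the degree.
That proof is not effective, and no explicit bound is known even in degree two.

Explicit bounds do exist for a restricted problem, in which one counts only
the cycles that are $\de$--distant from singular points and infinity.
Ilyashenko and Llibre \cite{IL} bounded the number of such cycles around a
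focus by
\begin{equation}\label{old}
|\log\sigma|\exp\big(\exp(10^{25}\de^{-31}\kappa^{-2})\big)
\end{equation}
for normalized quadratic fields that are $\sigma$--distant from centers and
$\kappa$--distant from fields with a line of singular points. Fishkin
\cite{Fi} removed $\sigma$; his bound is again a double exponential, in $\de$
and $\kappa$. For very small $\kappa$, uniqueness of the cycle is announced in
\cite{IL}, and a related qualitative result is due to Dumortier and Rousseau
\cite{DR}.

Here we obtain \emph{an explicit bound that is polynomial in $1/\de$ and holds
for all normalized quadratic fields}. We do not reach an explicit bound
independent of $\de$. Thus \cite{OA}, which we do not use, is qualitatively
stronger as $\de\to0$, but it gives no numerical bound for any $\de$.

\subsection{Normalized fields}
A quadratic field is called \emph{normalized} if it has the form
\begin{equation}\label{vf}
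\dot z=(\la+i)z+Az^2+Bz\bar z+C\bar z^2,\qquad
\la\ge0,\quad |A|,|C|\le1,\quad |B|\le2.
\end{equation}
This class contains the three normal forms of \cite{IL} and is invariant under
rotations. We use the following classical facts \cite{Co}. A closed orbit of a
quadratic field is convex and surrounds exactly one singular point, which is a
focus or a center. There are at most two such points.

\subsection{Center conditions}
Put
\begin{gather*}
g_1=\la,\qquad g_2=\im(AB),\qquad
g_3=\im[(2A+\bar B)(A-2\bar B)\bar BC],\\
g_4=\im[(2A+\bar B)(|B|^2-|C|^2)\bar B^2C],\qquad
\sigma=|g_1|+\dots+|g_4|.
\end{gather*}
Let $P$ be the Poincar\'e map of \eqref{vf} on the positive semiaxis near $0$,
and write $P(x)-x=\sum_{n\ge1}c_nx^n$. The $c_n$ are entire functions of $\la$
and of the real and imaginary parts of $A,B,C$, and $c_1=e^{2\pi\la}-1$.

\begin{Thm}[\cite{Ba,Zo,IL}]\label{bautin}
For $\la=0$ all the $c_n$ are polynomials belonging to the ideal
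$(g_2,g_3,g_4)$. Moreover,
\[
c_3=-2\pi g_2,\qquad c_5=-\tfrac{2\pi}3g_3+\beta_1g_2,\qquad
c_7=-\tfrac{5\pi}4g_4+\gamma_1g_3+\gamma_2g_2,
\]
where $|\beta_1|,|\gamma_1|,|\gamma_2|\le10^7$ for normalized fields.
\end{Thm}

The first assertion is Bautin's theorem in the form given by
\.Zo\l\k{a}dek. The polynomials $\beta_1,\gamma_1,\gamma_2$ are written out in
the appendix of \cite{IL}, and the crude bound $10^7$ follows by adding the
moduli of their terms.

\subsection{Tame cycles}
Throughout the paper $0<\de<0.1$.

\begin{Def}
A closed orbit of \eqref{vf} surrounding $0$ is \emph{$\de$--tame} if it lies
in the disc $|z|\le\de^{-1}$ and its distance to every real singular point
other than $0$ is at least $\de$.
\end{Def}

The cycles counted in \cite{IL} also surround $0$, but they have to avoid the
complex singular points as well. So our class is larger.

\subsection{Main result}

\begin{Thm}[Main Theorem]\label{main}
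Every normalized quadratic vector field has at most
\[
\de^{-10^{14}}
\]
$\de$--tame limit cycles, counted with multiplicities.
\end{Thm}

We have made no attempt to optimize the exponent. The following consequence
covers both nests and involves no normalization.

\begin{Cor}\label{cor}
An arbitrary quadratic vector field has at most $\de^{-10^{16}}$ limit cycles
that lie in the unit disc at distance at least $\de$ from its real singular
points.
\end{Cor}

\subsection{Growth and zeros}
Like \cite{IL}, we count the zeros of a displacement function by comparing an
upper and a lower estimate for it. We need the Growth--and--Zeros Theorem in
its conformally invariant form, cf.\ \cite{IY}. The hyperbolic metric of a
domain $\Omega$ has curvature $-1$; its density at $s$ is at most
$2/\dist(s,\partial\Omega)$.

\begin{Thm}\label{gz}
Let $D$ be bounded and holomorphic in a bounded simply connected domain
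$\Omega$, and let $D(s_*)\ne0$. Then $D$ has at most
$e^{d}\log(\sup|D|/|D(s_*)|)$ zeros within hyperbolic distance $d$ of $s_*$.
\end{Thm}

This is Jensen's inequality in the unit disc, together with
$\log\coth(d/2)\ge e^{-d}$.

The main task is to construct $\Omega$ with $d=O(\log(1/\de))$. For this we
cut a cycle into two arcs, one almost contracting in forward time and the
other in backward time. This is possible because the cycle is convex and the
divergence is an affine function. Along each arc we continue the solutions in
real time until they fall onto a strongly attracting slow curve, and there we
use complex time. Continuation along complex paths is a familiar device in
singular perturbation theory, see \cite{BFSW}. The parameter $\sigma$ is
removed by division with bounds in the Bautin ideal, an idea of \cite{FY} and
\cite{Fi}.

\section{Lower estimate of the displacement}

\subsection{The Abel equation}
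In polar coordinates \eqref{vf} reads
\[
\dot r=r(\la+rf),\qquad \dot\te=1+rg,\qquad
f+ig=Ae^{i\te}+Be^{-i\te}+Ce^{-3i\te}.
\]
Here $|f|,|g|\le4$ and $|g'|\le6$; a prime denotes $d/d\te$. Put
\[
u=1/r,\quad v=u+g,\quad H=\la g-f,\quad a=-gH,\quad b=g'+\la g+H.
\]
The functions $f,g,H,b$ are cubic forms in $\cos\te,\sin\te$. In particular,
they change sign under $\te\mapsto\te+\pi$. Where $\dot\te=rv>0$ we have
\begin{equation}\label{ueq}
(\log u)'=-\frac{\la u+f}{v}=-\la+\frac Hv,
\end{equation}
\begin{equation}\label{abel}
v'=-\la v+b+\frac av.
\end{equation}
The variable $\rho=1/v$ is that of Cherkas \cite{Ch}. It satisfies
\begin{equation}\label{rho}
\rho'=\la\rho-b\rho^2-a\rho^3.
\end{equation}

A closed orbit around $0$ is convex, hence transversal to the rays from $0$.
As $\dot\te=1$ at the zeros of $g$, we have $v>0$ on this orbit and inside it.
Convexity also gives $u''+u\ge0$, whence
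$u(\te+t)\ge u(\te)\cos t+u'(\te)\sin t$ for $|t|\le\pi$. Further,
\eqref{ueq} shows that $u'\le8$ wherever $u\ge8$. So on any closed orbit
around $0$,
\begin{equation}\label{convex}
|u'|\le\max u,\qquad \max u\le\max(8,\min u)+16\pi.
\end{equation}

If $a\equiv0$, then \eqref{abel} is linear, and there is at most one limit
cycle around $0$, counted with multiplicity. Until Section \ref{sec:cor} we
assume that $a\not\equiv0$ and that a $\de$--tame limit cycle exists.

\subsection{A bound for the trace}

\begin{Lem}\label{trace}
We have $\la\le6\log(1/\de)$.
\end{Lem}

\begin{proof}
We may suppose $\la>4$. Let $F=\max|f|=\max f$, and consider a $\de$--tame
cycle. At the maximum of $u$ we have $\la u=-f$, so $u\le F/\la\le1$
everywhere. Since $v>0$ and $g(\te+\pi)=-g(\te)$, it follows that
$|g|\le F/\la$ and $v\le2F/\la$. By Bernstein's inequality $|f'|\le3F$, so
there is an interval on which $f\ge0$ and $\int f\ge F/3$. By \eqref{ueq},
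$\log u$ drops on this interval by at least $\la/6$. But $\de\le u\le1$.
\end{proof}

From now on
\[
\e=\de^{1000},\qquad L=\log(1/\e)>2300.
\]
Since $|a|\le16(1+\la)$ and $|b|\le10+8\la$, Lemma \ref{trace} gives
\begin{equation}\label{size}
\la\le0.006L,\qquad |a|,|b|\le L,\qquad Le^{2\pi(\la+2)}\le e^{L/20}.
\end{equation}

\subsection{The Poincar\'e map near zero}\label{near}
Replace $\la$ by any complex number of modulus at most $\la+1$, and the real
and imaginary parts of $A,B,C$ by complex numbers within $\e$ of them. As long
as $|\rho|\le\e^{1/2}$, equation \eqref{rho} gives
$|\rho'|\le(\la+2)|\rho|$. Hence a complex solution with $|\rho|\le\e$ at some
point of $[0,2\pi]$ exists on the whole segment, and its modulus varies there
by a factor at most $\e^{-1/20}$. As $\rho=r/(1+rg)$, the map $P$ is
holomorphic for $|x|\le\e^2$, and $|P|\le\e$ there.

\begin{Lem}[First Main Lemma]\label{lower}
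We have $m:=\max_{|x|=\e^2}|P(x)-x|\ge\e^{17}\sigma$.
\end{Lem}

\begin{proof}
The Cauchy inequalities give $\la\le c_1\le m\e^{-2}$ and
$|c_n|\le m\e^{-14}$ for $n\le7$. Fix $A,B,C$ and regard these $c_n$ as
functions of $\la$. They are bounded by $\e^{-14}$ in the disc of radius
$\la+1$, so $|c_n(\la)-c_n(0)|\le2\e^{-14}\la$ by the Schwarz lemma. Thus
$|c_n(0)|\le3m\e^{-16}$. Solving the triangular system of Theorem
\ref{bautin} for $g_2,g_3,g_4$, we get
$\sigma\le10^{16}m\e^{-16}\le m\e^{-17}$.
\end{proof}

\section{Complex extension of the displacement}

\subsection{The gap}
The next lemma does the work of the assumption on $\kappa$ in \eqref{old}. Its
proof is postponed to Section \ref{sec:gap}.

\begin{Lem}[Second Main Lemma]\label{gap}
At most one $\de$--tame closed orbit has $\min v\le\e$. If such an orbit
exists, it is hyperbolic.
\end{Lem}

In this section and the next we fix a $\de$--tame limit cycle $\gamma$ whose
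periodic solution $v_\gamma$ satisfies $v_\gamma\ge\e$, and we count the
cycles inside $\gamma$.

Any solution $v\ge v_\gamma$ of \eqref{abel} satisfies
$|(\log v)'|\le\la+2$ where $v\ge L$. So it exists for all $\te$, and on any
interval of length $2\pi$,
\begin{equation}\label{osc}
\max v\le e^{L/20}\max(1,\min v).
\end{equation}
In particular $\log v_\gamma$ oscillates by at most $1.05L$, and \eqref{abel}
gives
\begin{equation}\label{exact}
\Big|\int_I\Big(\frac b{v_\gamma}+\frac a{v_\gamma^2}\Big)d\te\Big|\le2L
\quad\text{for every interval $I$ with $|I|\le2\pi$.}
\end{equation}

\subsection{Choice of two cross--sections}
Write $a_\pm=\max(\pm a,0)$.

\begin{Lem}\label{two}
After a rotation of the plane, $a(0)=0$ and there is $\tau\in[0,2\pi]$ such
that every solution $v\ge v_\gamma$ satisfies
\begin{equation}\label{wrong}
\int_\tau^{2\pi}\frac{a_-}{v^2}\,d\te\le24L,\qquad
\int_0^\tau\frac{a_+}{v^2}\,d\te\le24L.
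\end{equation}
\end{Lem}

\begin{proof}
It suffices to consider $v=v_\gamma$. The divergence of \eqref{vf} equals
$2\la+r(3f+g')$. By \eqref{ueq} and \eqref{abel},
\[
\frac{\operatorname{div}}{\dot\te}=2\la+\frac{b-4H}v
=\Big(\log\frac v{u^4}\Big)'-\la-\frac a{v^2}.
\]
By \eqref{convex}, $\log u$ oscillates on $\gamma$ by at most
$\log(60/\de)\le0.003L$. Hence the integrals of $\operatorname{div}/\dot\te$
and of $-a/v^2$ over an arc of $\gamma$ differ by at most $2L$.

The zeros of $a$ cut the circle into at most $12$ arcs. Call an arc
\emph{large} if $\int|a|v^{-2}>2L$ over it. Over a large arc there is a point
of $\gamma$ at which the divergence has the sign of $-a$. An affine function
cannot have signs $+,-,+,-$ at four cyclically ordered points of a convex
curve. Therefore the large arcs with $a>0$ are cyclically consecutive among
all large arcs. So there are zeros $\alpha\le\tau\le\alpha+2\pi$ of $a$ such
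that the large arcs with $a<0$ lie in $[\alpha,\tau]$ and those with $a>0$ lie
in $[\tau,\alpha+2\pi]$. Rotate the plane so that $\alpha=0$.
\end{proof}

Let $s_\gamma=1/v_\gamma(\tau)\le1/\e$. For $0<s\le s_\gamma$ let $v(\te,s)$
be the solution of \eqref{abel} with $v(\tau,s)=1/s$. Our displacement
function is
\[
D(s)=\frac1{v(2\pi,s)}-\frac1{v(0,s)}.
\]
Its zeros correspond, with multiplicities, to $\gamma$ and the closed orbits
inside $\gamma$. By Subsection \ref{near}, $D$ extends holomorphically to
$|s|<\e$. It remains to extend it near the segment $K=[\e/2,s_\gamma]$, which
may be empty. By \eqref{osc},
\begin{equation}\label{range}
\e\le v(\te,s)\le\e^{-2}\qquad\text{for } s\in K,\ \te\in[0,2\pi].
\end{equation}

In the next three subsections we work on $[\tau,2\pi]$. The arc $[0,\tau]$ is
treated in the same way after the substitution $\te\mapsto2\pi-\te$. This
changes the signs of $\la,a,b$, and the sign of $\la$ will play no role.

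\subsection{Continuation in real time}
Put $W=|b|/v+2|a|/v^2$.

\begin{Lem}\label{real}
Let $v$ be a positive solution of \eqref{abel} on $[\te',\te'']$, and let
\[
J(\te)=\frac{\partial\log v(\te)}{\partial\log v(\te')}
=\frac{v(\te')}{v(\te)}\exp\Big(-\int_{\te'}^{\te}\big(\la+av^{-2}\big)\Big),
\qquad M=1+\int_{\te'}^{\te''}WJ\,d\te.
\]
For complex $\eta_0$ with $|\eta_0|\le1/(6M)$, the solution with initial value
$v(\te')e^{\eta_0}$ exists on $[\te',\te'']$ and equals $ve^\eta$ with
$|\eta|<1/4$.
\end{Lem}

\begin{proof}
We have $J'/J=-b/v-2a/v^2$, so $|J'|\le WJ$ and $J\le M$. Also
\[
\eta'=\frac bv(e^{-\eta}-1)+\frac a{v^2}(e^{-2\eta}-1).
\]
As long as $|\eta|\le1/4$, this gives $|(\eta/J)'|\le2WJ|\eta/J|^2$.
Integrating, we get $|\eta/J|\le1/(6M-2(M-1))$. Hence $|\eta|$ never reaches
$1/4$.
\end{proof}

\subsection{Continuation in complex time}
The functions $e^{3i\te}g$, $e^{3i\te}H$, $e^{3i\te}b$ are polynomials of
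degree at most $3$ in $e^{2i\te}$. Let $\zeta_j$ be their roots, at most nine
with multiplicities; we omit $b$ if $b\equiv0$. For real $\te$ put
\[
\om=\Big((1+|\la|)^2+\sum_j|e^{2i\te}-\zeta_j|^{-2}\Big)^{1/2},\qquad
\ell=\frac1{1000\,\om}.
\]
The logarithmic derivative of each of $g,H,b$ is $-3i$ plus at most three
terms $2ie^{2i\te}/(e^{2i\te}-\zeta_j)$. So for real $\te_0$ with
$\om(\te_0)<\infty$ and complex $\te$ with $|\te-\te_0|\le2\ell(\te_0)$,
\begin{equation}\label{logder}
|a'/a|\le20\,\om(\te_0),\qquad |b'/b|\le10\,\om(\te_0).
\end{equation}

Where $a>0>b$, equation \eqref{abel} has the slow curve $v=-a/b$, which
attracts at the rate $k=b^2/a$. Define the compact set
\[
S=\{\te\in[\tau,2\pi]:\ a>0>b,\ \ \om\le\e^{-4},\ \ k\ge10^6\om\}.
\]
For $\te\in S$ let $\te^*$ be the right end of the component of $S$ containing
$\te$. Put
\[
S_0=\Big\{\te\in S:\ \int_\te^{\te^*}k\ge300L\Big\},\qquad
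V=\frac{|b|\,\ell}{200}.
\]
After clearing denominators, $\om^2=\e^{-8}$ and $b^4=10^{12}a^2\om^2$ become
trigonometric polynomial equations of degrees at most $18$ and $30$. Together
they have at most $96$ isolated roots on the circle. Hence $S$ has at most
$100$ components, and $S_0$ is a union of at most $100$ closed intervals.

\begin{Lem}\label{landing}
For every $\te_0\in S_0$ there is $\te_2\in(\te_0,2\pi]$ with the following
property. The transition map of \eqref{abel} from $\te_0$ to $\te_2$ extends
holomorphically from $(0,2V(\te_0)]$ to the disc $|v|\le2V(\te_0)$, and the
ratio of any two of its values differs from $1$ by at most $e^{-40L}$.
\end{Lem}

\begin{proof}
The subscript $0$ denotes values at $\te_0$. Let $\te_1=\te_0+\ell_0$ and
$\te_2=\max(\te_0^*,\te_0+2\ell_0)$. Since $a(2\pi)=0$, \eqref{logder} implies
$\te_2\le2\pi$. Introduce
\[
w=v|b_0|/a_0,\qquad y=k_0(\te-\te_0),\qquad R=k_0\ell_0\ge1000.
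\]
The initial disc becomes $|w|\le R/100$, and \eqref{abel} becomes
\[
w\frac{dw}{dy}=\frac a{a_0}-\frac b{b_0}w-\frac\la{k_0}w^2=:-(w-1)+E.
\]
By \eqref{logder} and $|\la|\ell_0\le10^{-3}$, we have $|E|\le0.03+0.031|w|$
for $|y|,|w|\le R$. We continue the solution in three steps.

\emph{Step 1.} Solve $dy/dt=w$, $dw/dt=-(w-1)+E$, $y(0)=0$, for
$0\le t\le R/50$. While $|y|,|w|\le R$, we have
$d|w-1|/dt\le-0.9(|w-1|-0.07)$. Therefore
\[
|w-1|\le0.07+0.011Re^{-0.9t},\qquad |y|\le R/20.
\]
So the solution exists up to $t=R/50$, and at that moment $|w-1|\le0.1$.

\emph{Step 2.} Continue along the straight segment from the point $y$ just
reached to $y=R$, that is, to $\te=\te_1$. Its direction $e^{i\varphi}$ has
$|\sin\varphi|\le1/20$. On the circle $|w-1|=1/4$ we have
$\cos(\varphi-\arg w)>0.95$ and $|E|<0.07$, so $|w-1|$ decreases there. Thus
$|w-1|<1/4$ on the whole segment.

\emph{Step 3.} Continue along $[\te_1,\te_2]$ and use the variable
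$\tilde w=-vb/a$. At $\te_1$ we have $|\tilde w-1|<1/3$. The equation is
\[
\tilde w'=-k\,\frac{\tilde w-1}{\tilde w}-\mu\tilde w,\qquad
\mu=\la+\frac{a'}a-\frac{b'}b.
\]
Here $|\mu|\le10^{-4}k$, by \eqref{logder} and the definition of $S$. In the
disc $|\tilde w-1|\le1/3$ we have $\re(1/\tilde w)\ge3/4$, so this disc is
invariant. For two solutions in it,
$\re(1/(\tilde w_1\tilde w_2))\ge7/16$, whence
\[
(\log|\tilde w_1-\tilde w_2|)'
=-k\re\frac1{\tilde w_1\tilde w_2}-\mu\le-0.4k.
\]
By \eqref{logder}, $\int_{\te_0}^{\te_1}k\le2\int_{\te_1}^{\te_1+\ell_0}k$.
Hence $\int_{\te_1}^{\te_2}k\ge100L$, and the estimate of the ratio follows.

Each step is holomorphic in the initial value. For a positive initial value,
$w$ stays positive and $\te$ is real and increasing. So we recover the real
transition map.
\end{proof}

\subsection{The radius of extension}
For $s\in K$ let $\te_+(s)$ be the first point $\te\in S_0$ at which
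$v(\te,s)\le V(\te)$. If there is none, put $\te_+(s)=2\pi$. The function
$\te_+$ is monotone. Let $M_+(s)$ be the number $M$ of Lemma \ref{real} for
the solution $v(\cdot,s)$ on $[\tau,\te_+(s)]$.

\begin{Lem}\label{disc}
For $s_0\in K$, the function $1/v(2\pi,s)$ extends holomorphically to the disc
$|s-s_0|<s_0/(12M_+(s_0))$.
\end{Lem}

\begin{proof}
In this disc $|\log(s/s_0)|\le1/(6M_+(s_0))$, so Lemma \ref{real} carries the
solutions to $\te_+(s_0)$. Suppose that $\te_+(s_0)<2\pi$. At this point
$|v|\le2V$, so Lemma \ref{landing} carries them on to $\te_2$. There they have
the form $v(\te_2,s_0)e^{\eta_0}$ with $|\eta_0|\le2e^{-40L}$.

Apply Lemma \ref{real} again, to $v(\cdot,s_0)$ on $[\te_2,2\pi]$. By
\eqref{size}, \eqref{wrong} and \eqref{range}, we now have $J\le e^{28L}$ and
$W\le3Le^{2L}$. Thus $6M\le e^{31L}$, and the solutions reach $2\pi$ without
vanishing.
\end{proof}

The next estimate is the reason why the final bound is polynomial.

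\begin{Lem}\label{length}
We have $\displaystyle\int_KM_+(s)\,\frac{ds}s\le6\cdot10^8L$.
\end{Lem}

\begin{proof}
For fixed $\te$ we have $J\,ds/s=|d\log v|$. If $\te<\te_+(s)$, then
$v(\te,s)\ge\underline v(\te)$, where $\underline v=V$ on $S_0$ and
$\underline v=v_\gamma$ elsewhere. By Fubini's theorem,
\[
\int_K(M_+-1)\frac{ds}s
\le\int_\tau^{2\pi}\!\int_{\underline v}^\infty W\,\frac{dv}v\,d\te
=\int_\tau^{2\pi}\Phi\,d\te,\qquad
\Phi=\frac{|b|}{\underline v}+\frac{|a|}{\underline v^2}.
\]

We use the inequality
$|e^{i\varphi}-\zeta|\ge\dist(\varphi,\arg\zeta+2\pi\mathbb Z)/\pi$. It shows
that the set $\{\om>\e^{-4}\}$ has measure at most $230\e^4$, so it
contributes at most $1$ to $\int\Phi$. It also gives
\[
\int_{\{\om\le\e^{-4}\}}\om\,d\te\le2\pi(1+|\la|)+9\cdot2\pi(1+4L)\le230L.
\]
On $S_0$ we have $k\ell\ge1000$, so $\Phi\le240/\ell=2.4\cdot10^5\om$. Hence
$S_0$ contributes at most $5.6\cdot10^7L$.

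The rest of $[\tau,2\pi]$ splits into at most $250$ intervals on which $a$ and
$b$ keep their signs. On them $\underline v=v_\gamma$. Put
$X=b/v_\gamma+a/v_\gamma^2$. There are three cases.
\begin{itemize}
\item If $ab\ge0$, then $X$ keeps its sign and $\Phi=|X|$.
\item If $a<0<b$, then $\Phi=X+2a_-/v_\gamma^2$.
\item If $a>0>b$, then $2|b|/v_\gamma\le k+a/v_\gamma^2$. This means
$|b|/v_\gamma\le k+X$, so $\Phi\le2k+3X$.
\end{itemize}
By \eqref{exact} and \eqref{wrong}, the terms containing $X$ or $a_-$
contribute at most $1548L$. In the third case either $k<10^6\om$ or
$\te\in S\setminus S_0$. So the terms $2k$ contribute at most
$2(10^6\cdot230L+100\cdot300L)$. Adding these bounds and
$\int_Kds/s\le2L+1$, we obtain the lemma.
\end{proof}

\subsection{The domain $\Omega$}
Let $M_-$ be the analogue of $M_+$ for the arc $[0,\tau]$. Put
\[
\Omega=\{|s|<\e\}\cup\bigcup_{s_0\in K}
\Big\{|s-s_0|<\frac{s_0}{12(M_+(s_0)+M_-(s_0))}\Big\}.
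\]

\begin{Lem}[Third Main Lemma]\label{domain}
The domain $\Omega$ is bounded and simply connected, and $D$ extends
holomorphically to it. The hyperbolic distance in $\Omega$ from any point of
the disc $|s|\le\e/2$ to any point of $[0,s_\gamma]$ is at most
$3\cdot10^{10}L$.
\end{Lem}

\begin{proof}
The domain is a connected union of discs with real centers, so it retracts
vertically onto an interval. Two of these discs that meet have a common real
interval, on which both extensions are given by the real transition maps.
Hence the extensions agree. By Lemma \ref{length}, the distance in question is
at most $4+24\cdot2\cdot6\cdot10^8L$.
\end{proof}

\section{Upper estimate of the displacement}

We need an upper estimate of $D$ proportional to $\sigma$, to match Lemma
\ref{lower}.

\subsection{Complex parameters}
Fix $\psi$ such that $Be^{i\psi}$ is real. Include our field in the family
\[
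A=(t_3+2t_1+it_2)e^{i\psi},\qquad B=t_1e^{-i\psi},\qquad
C=(t_5+it_4)e^{-3i\psi}
\]
with parameter $\Lambda=(\la,t_1,\dots,t_5)$, and let $\Lambda_0$ correspond
to our field. The coefficients of $g,a,b$ are polynomials in $\Lambda$, and we
extend them to complex $\Lambda$. Let $\Delta$ be the polydisc of radius
$\beta=\exp(-\e^{-10})$ about $\Lambda_0$. The angle $\tau$ and the domain
$\Omega$ stay fixed.

\begin{Lem}\label{param}
The function $D$ extends holomorphically to $\Omega\times\Delta$, and
$|D|\le8/\e$ there.
\end{Lem}

\begin{proof}
For $|s|<\e$ this follows from Subsection \ref{near}. On any other disc of
$\Omega$, each of the two transition maps was built from at most five stages:
two applications of Lemma \ref{real} and the three steps of Lemma
\ref{landing}. Keep the numbers $\te_0,\te_1,\te_2,b_0,R$ fixed. Step 1 is the
flow of
\[
\frac{d\te}{dt}=\frac v{|b_0|},\qquad \frac{dv}{dt}=\frac{a+bv-\la v^2}{|b_0|}
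\]
for time $R/50$. By \eqref{range}, applied at $\te_0$ and $\te_1$, we have
$V(\te_0)\ge\e$ and $a_0/|b_0|\ge0.8\e$. Hence $|b_0|\ge\e$ and $R\le\e^{-2}$.
Each of the other stages is equation \eqref{abel} along a straight segment,
and $|v|\ge\e/2$ on it. We parametrize the segment by $t\in[0,1]$ and treat
its initial point as an additional variable. In all stages
$|v|\le2\e^{-2}$ and $|\im\te|\le1$.

Consequently, in the $\e/4$--neighborhoods of these trajectories and for
$\Lambda\in\Delta$, the right-hand sides are holomorphic, and their first
derivatives in all variables and parameters are bounded by $\e^{-6}$. Each
stage lasts at most $\e^{-2}$. By the Gronwall inequality it amplifies a
perturbation of the data and parameters by a factor at most $\exp(\e^{-9})$.
Since $\beta\exp(5\e^{-9})<\e/4$, all stages persist for $\Lambda\in\Delta$,
and $|v|\ge\e/4$ at the end.

The extensions on two overlapping discs agree for real $s$ and real $\Lambda$
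near $\Lambda_0$. Hence they agree identically.
\end{proof}

\subsection{Division in the Bautin ideal}
Put $p=2t_3+5t_1$, $N=t_1^2-t_4^2-t_5^2$ and
\[
G_1=\la,\qquad G_2=t_1t_2,\qquad G_3=t_1pt_4t_3,\qquad G_4=t_1^2pt_4N.
\]
In our family $g_1=G_1$, $g_2=G_2$ and
\[
g_3=G_3+\big((p+2t_3)t_5-2t_2t_4\big)G_2,\qquad g_4=G_4+2t_1t_5NG_2.
\]
At $\Lambda_0$ both coefficients of $G_2$ have modulus at most $16$, so
$\sum|G_j(\Lambda_0)|\le33\sigma$. The ideal generated by the $g_j$ is
\begin{equation}\label{ideal}
\I=(\la)+t_1\Big[(t_2)+p\,t_4\big[(t_3)+(t_1N)\big]\Big].
\end{equation}
We say that a function on a polydisc \emph{belongs} to an ideal if its germ at
every point lies in the corresponding ideal of germs.

\begin{Lem}\label{upper}
We have $|D(s,\Lambda_0)|\le8\e^{-1}\beta^{-7}\sigma$ for all $s\in\Omega$.
\end{Lem}

\begin{proof}
By Krull's intersection theorem, membership in an ideal of germs is expressed
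by linear conditions, each involving finitely many Taylor coefficients. So it
is preserved under locally uniform limits and under analytic continuation in
$s$. For small $s$ let $x=x(s,\Lambda)$ be the value of $r$ at $\te=0$. Then
\begin{equation}\label{DP}
D=\frac{P(x)-x}{(1+g(0)P(x))(1+g(0)x)}.
\end{equation}
All the $c_n$ belong to $\I$ by Theorem \ref{bautin}. Hence $D(s,\cdot)$
belongs to $\I$ for small $s$, and so for all $s\in\Omega$.

Let $F$ be holomorphic in a polydisc of radius $\nu$, with supremum norm
$\|F\|$. We use two operations.

(i) Suppose that $F$ belongs to $(t)+\I'$, where $t$ is a coordinate and the
generators of $\I'$ do not involve $t$. Let $t^0$ be the value of $t$ at the
center. If $|t^0|\ge\nu$, then $|F|\le\|F\||t^0|/\nu$, and we stop. Otherwise
$F|_{t=0}$ belongs to $\I'$. By the Schwarz lemma, its central value differs
from that of $F$ by at most $2\|F\||t^0|/\nu$.

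(ii) Suppose that $F$ belongs to $\phi\I'$, where $\phi$ is a polynomial of
degree $j\le2$ in one of the coordinates, with constant leading coefficient of
modulus at least $1$. Then $F/\phi$ belongs to $\I'$. For fixed values of the
other coordinates, some concentric circle of radius in $[\nu/2,\nu)$ stays at
distance at least $\nu/16$ from the roots of $\phi$. By the maximum principle,
$|F/\phi|\le(16/\nu)^j\|F\|$ in the polydisc of radius $\nu/2$.

Start from $F=D(s,\cdot)$ and follow \eqref{ideal}. Apply (i) with $\la$, (ii)
with $t_1$, (i) with $t_2$, (ii) with $p$ and $t_4$, (i) with $t_3$, and (ii)
with $t_1$ and $N$. In all these operations $\nu\ge\beta/16$. We obtain
\[
|F(\Lambda_0)|\le(256/\beta)^6\|F\|\sum|G_j(\Lambda_0)|
\le\beta^{-7}\sigma\|F\|,
\]
and Lemma \ref{param} completes the proof.
\end{proof}

\subsection{Proof of the Main Theorem}
Since $\gamma$ is isolated, $D\not\equiv0$, and so $\sigma>0$ by Lemma
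\ref{upper}. Take a point $x$ at which the maximum in Lemma \ref{lower} is
attained. By Subsection \ref{near} it corresponds to a point $s_*$ with
$|s_*|\le\e/2$. By \eqref{DP}, $|D(s_*)|\ge\e^{17}\sigma/2$. Thus $\sigma$
cancels:
\[
\log\frac{\sup_\Omega|D|}{|D(s_*)|}\le7\e^{-10}+18L+\log16\le\e^{-11}.
\]
By Theorem \ref{gz} and Lemma \ref{domain}, $D$ has at most
$\e^{-11-3\cdot10^{10}}$ zeros on $[0,s_\gamma]$.

Now take any finite set of $\de$--tame limit cycles. Remove the exceptional
cycle of Lemma \ref{gap} if it is present, and let $\gamma$ be the outermost
of the remaining ones. The total multiplicity of the set is then at most
\[
1+\de^{-1000(11+3\cdot10^{10})}\le\de^{-10^{14}}.
\]
This proves Theorem \ref{main}, subject to Lemma \ref{gap}.

\section{Proof of the Second Main Lemma}\label{sec:gap}

Consider a $\de$--tame closed orbit with $\min v\le\e$. By \eqref{ueq}, the
logarithm of its multiplier is
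\[
\chi=-\int_0^{2\pi}\frac{Hu}{v^2}\,d\te.
\]
We will show that
\begin{equation}\label{sign}
\chi H(\te_0)<0\qquad\text{whenever } v(\te_0)\le\e.
\end{equation}
Let $h=\max|H|$; then $0<h\le4(1+\la)\le\de^{-2}$. Since $\min u\le5$,
\eqref{convex} gives $u,|u'|\le60$. Hence
\begin{equation}\label{Hv}
|v'|\le66,\qquad |H|=v\,|\la+u'/u|\le\de^{-3}v.
\end{equation}

\subsection{Distance to the roots of $H$}
Put $d=\de^5$. We claim that
\begin{equation}\label{far}
v(\te_0)\le d\quad\Longrightarrow\quad
g<0\ \text{ and }\ H\ne0\ \text{ on }[\te_0-d,\te_0+d].
\end{equation}
Indeed, on this segment $|u(\te_0)+g(\te)|\le7d$, so $-g(\te)\ge\de/2$. The
point with polar angle $\te$ and radius $-1/g(\te)$ is therefore within
$14\de^3+\de^4<\de$ of the orbit. If $H(\te)=0$, this point is singular, which
contradicts tameness.

The cubic form $H$ can be written as $c\sin(\te-\varphi_1)Q(\te)$, where $Q$
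is either $\sin(\te-\varphi_2)\sin(\te-\varphi_3)$ or
$\sin^2(\te-\varphi_2)+c'\cos^2(\te-\varphi_2)$ with $0<c'\le1$. In the second
case put $\varphi_3=\varphi_2$. In both cases $|c|\ge h$, and so
\begin{equation}\label{cubic}
|H(\te)|\ge\frac h8\prod_{j=1}^3\dist(\te,\varphi_j+\pi\mathbb Z).
\end{equation}

\subsection{The sign of $H$ where $v$ is small}

\begin{Lem}\label{onesign}
The sign of $H$ is the same at all points where $v\le\de^{30}$.
\end{Lem}

\begin{proof}
Suppose that the signs differ at two such points $\te_0,\te_1$. By
\eqref{far}, these points are more than $d$ apart modulo $\pi$, and both are
more than $d$ away from the real roots of $H$. One of them is at least $d/2$
away from $\varphi_2+\pi\mathbb Z$. At that point \eqref{cubic} gives
$|H|\ge hd^3/32$. By \eqref{Hv}, $h\le32\de^{12}\le\de^{10}$.

The coefficient of $e^{-3i\te}$ in $H$ has modulus $|\la+i||C|/2$, so
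$|C|\le2\de^{10}$. The function $l=1+r\im(Ae^{i\te}+Be^{-i\te})$ is affine in
the plane, $l(0)=1$, and $|l-rv|\le2\de^9$ on the orbit. Thus $l\le3\de^9$ at
our two points, hence on the chord joining them. By convexity the same holds
on the arc of the orbit that lies beyond this chord as seen from $0$. On this
arc $v\le60\cdot5\de^9\le d$. By \eqref{far}, $H$ does not vanish on the arc,
a contradiction.
\end{proof}

\subsection{The multiplier}
Suppose that $v(\te_0)\le\e$ and $\chi H(\te_0)\ge0$. Then
$\int|H|uv^{-2}$ is at most twice the integral over the set where
$HH(\te_0)<0$. On that set $v>\de^{30}$ by Lemma \ref{onesign}. Since
$\de\le u\le60$, we get
\begin{equation}\label{small}
\int_0^{2\pi}\frac{|H|}{v^2}\,d\te\le240\pi h\de^{-61}\le h\de^{-64}.
\end{equation}

Let $|t|\le\de^{500}$. The numbers $H(\te_0\pm t)$ have the same sign, and
$|H''|\le9h$. So, by \eqref{Hv},
\[
|H(\te_0+t)|\le|H(\te_0+t)+H(\te_0-t)|\le2|H(\te_0)|+9ht^2\le\de^{996}.
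\]
The Cauchy--Schwarz inequality and \eqref{small} now give
\[
\int_{|\te-\te_0|\le\de^{500}}\frac{|a|}v\,d\te
\le4\big(2\de^{1496}\de^{-66}\big)^{1/2}\le6\de^{715}.
\]
Write \eqref{abel} as $v'=\tilde b+a/v$ with $\tilde b=b-\la v$. Then
$|\tilde b'|\le30+90\la\le\de^{-4}$. Therefore
\[
0<v(\te_0\pm\de^{500})\le\e\pm\tilde b(\te_0)\de^{500}+\de^{996}+6\de^{715}
\]
for both signs, whence $|\tilde b(\te_0)|\le\de^{100}$.

By \eqref{far}, $a$ keeps its sign on $[\te_0-d,\te_0+d]$. Let $I$ be the
interval of length $\de^{100}$ with endpoint $\te_0$ on which
$(\te-\te_0)a\le0$. For $\te\in I$ we have $\int_{\te_0}^\te a/v\le0$, and so
\[
v(\te)\le\e+\de^{200}+\de^{196}/2\le\de^{196}.
\]
On the other hand, \eqref{far} and \eqref{cubic} give
$\int_I|H|\ge\frac h8\cdot\frac d2\cdot\frac{|I|^3}{12}=h\de^{305}/192$. Hence
$\int_I|H|v^{-2}\ge h\de^{-84}$. This contradicts \eqref{small} and proves
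\eqref{sign}. In particular, the orbit is hyperbolic.

Finally, suppose that two $\de$--tame closed orbits have $\min v\le\e$. Choose
$\te_0$ with $v(\te_0)\le\e$ on the inner one. The outer one surrounds no
singular point except $0$. So every closed orbit between the two is
$\de$--tame, and it has $v(\te_0)\le\e$. By \eqref{sign}, all these orbits are
hyperbolic with the same stability. This is impossible for two neighboring
fixed points of the return map. Lemma \ref{gap} is proved.

\section{Fields that are not normalized}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor}]
Take one of the at most two nests, and move its singular point to $0$. A cycle
of this nest that we have to count lies in $\de\le r\le2$. Let $X_1,X_2$ be
the linear and quadratic parts of the field. In polar coordinates,
\[
\dot r=r(p+rf),\qquad \dot\te=q+rg,
\]
where now $p,q$ are quadratic forms and $f,g$ are cubic forms in
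$\cos\te,\sin\te$.

After a possible reversal of time, $\dot\te>0$ on the cycle. Comparing its
points at angles $\te$ and $\te+\pi$, we see that $q>0$ and $|g|\le q/\de$.
Rescale time so that $\max q=1$. The first inequality in \eqref{convex} uses
only convexity, and it gives $|r'/r|\le2/\de$. So $|p+rf|\le5\de^{-2}q$ on the
cycle. Comparing opposite points again, we get $|p|\le5\de^{-2}q$ and
$|f|\le5\de^{-3}q$. Thus for unit vectors $\xi$,
\[
|X_1\xi|\le6\de^{-2}q(\xi),\qquad |X_2(\xi)|\le6\de^{-3}.
\]

Choose an orthonormal basis $\xi_1,\xi_2$ in which $q=\eta^2x^2+y^2$ with
$0<\eta\le1$. For $\xi=\sqrt{1-\eta^2}\,\xi_1+\eta\xi_2$ we have
$q(\xi)\le2\eta^2$, and
\[
\eta\le\eta|X_1\xi_2|\le|X_1\xi|+|X_1\xi_1|\le18\de^{-2}\eta^2.
\]
Hence $\eta\ge\de^2/18$. Pass to the coordinate $z=\eta x+iy$ and divide the
field by $\eta$. The linear part becomes $(\la+i)z$, and the quadratic
coefficients have modulus at most $6\de^{-3}\eta^{-3}\le\de^{-14}$. Multiply
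$z$ by $\de^{-14}$. If $\la<0$, also reverse time and conjugate $z$. The field
is now normalized, and all the cycles to be counted in this nest are
$\de^{15}$--tame. By Theorem \ref{main}, the two nests together contain at
most $2\de^{-15\cdot10^{14}}\le\de^{-10^{16}}$ of them.
\end{proof}

The corollary also applies to the second nest of a normalized field. A closed
orbit of \eqref{vf} that does not surround $0$ lies in $r\ge1/40$. Indeed,
$\dot\te>0$ and $u'\le8$ for $u\ge8$, so otherwise the orbit would make half a
turn around $0$ in backward time, contrary to its convexity. Rescaling by
$\de$, we conclude that at most $\de^{-3\cdot10^{16}}$ limit cycles of that
nest lie in $|z|\le\de^{-1}$ at distance at least $\de$ from the nonzero real
singular points.

\end{document}
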